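\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}\newcommand{\Ad}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathcal K}\newcommand{\OO}{\mathcal O}\newcommand{\YY}{\mathcal Y}
\newcommand{\LL}{\mathcal L}\newcommand{\EE}{\mathcal E}\newcommand{\VV}{\mathcal V}
\newcommand{\FF}{\mathfrak F}\newcommand{\q}{\mathfrak q}\newcommand{\p}{\mathfrak p}
\newcommand{\cc}{\mathfrak c}\newcommand{\Cl}{\mathfrak C}
\newcommand{\bv}{\mathbf v}\newcommand{\bw}{\mathbf w}
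\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\can}{\mathrm{can}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\htt}{\mathrm{ht}}\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Her}{Her}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[$p$-adic $L$-functions without ordinary locus]{$p$-adic $L$-functions for $P$-ordinary families on unitary groups without ordinary locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a unitary group of any signature attached to a CM field, and let $p$ be any odd prime at which $G$ is unramified. We construct $p$-adic standard $L$-functions for $P$-ordinary families on $G$. Nothing is assumed about the splitting of $p$, so the Shimura variety may have no ordinary point. The functions are analytic, of finite order, on a subvariety of the space of weights and Hecke characters cut out by explicit linear equations. When ordinary points exist these equations disappear and the functions are bounded. The proof multiplies Siegel Eisenstein series by Hodge--Tate coordinates and uses the maximum modulus principle to carry congruences from the cusps to non-ordinary points.
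\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Katz \cite{Kat78} obtained $p$-adic $L$-functions for CM fields by evaluating an Eisenstein measure at ordinary abelian varieties. Eischen, Harris, Li and Skinner \cite{EHLS} combined this idea with the doubling method to treat Hida families on unitary groups. Marcil \cite{Mar24} extended their construction to families that are ordinary only with respect to a parabolic subgroup $P$. His main theorem is conditional on several conjectures of $P$-ordinary Hida theory and on supercuspidality, multiplicity one and Gorenstein hypotheses. Parts of that framework have since been established in \cite{Mar26a,Mar26b}.

These constructions also restrict the prime. The places above $p$ must split in the CM extension, and the signature must be constant on the embeddings that induce a given $p$-adic place. This excludes a set of primes of positive density. For a Picard modular surface it excludes all inert primes, where the ordinary locus is empty. Hida theory and differential operators are available on the $\mu$-ordinary locus \cite{BR,EM,GHH26}, and $p$-adic $L$-functions are named in \cite{EM} as an anticipated application. The difficulty is that the doubling embedding then misses the ordinary locus of $U(n,n)$, on which the Eisenstein measure is defined.

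In rank one the shape of the answer is known. After Katz's divisibility results \cite{Kat81}, Schneider and Teitelbaum \cite{ST} treated imaginary quadratic fields at inert primes, and Kings and Sprang \cite{KiSp} treated all totally imaginary fields at unramified primes. Their $p$-adic $L$-functions live on varieties of characters satisfying a differential condition, and involve Hodge--Tate periods. Graham, van Hoften and Howe \cite{GHH25} spread the imaginary quadratic case over the modular curve, and \cite{AI} gives a different construction at non-split primes. D.~Liu \cite{LiuD} constructs distributions of finite order for a fixed representation of $\GL_n\times\GL_n$. The constructions of \cite{KiSp,LiuD} rest on Eisenstein--Kronecker classes, for which we know no counterpart among Siegel Eisenstein series.

In this article we remove both restrictions on $p$, in every rank and signature. A Kummer congruence is a sum of Eisenstein series of different weights. We multiply its terms by powers of a Hodge--Tate coordinate so that it becomes a function which makes sense away from the ordinary locus. The maximum modulus principle bounds this function by its $q$-expansions, provided that one uses cusps in every position at $p$. An estimate for local Whittaker integrals shows that all these expansions are small.

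\subsubsection*{Structure of this paper.}
Part 1 defines the parameter space and sets up $P$-ordinary theory on the $\mu$-ordinary locus. Its main point is that the ordinary projector has norm at most one on sums of forms of different weights. Part 2 contains the maximum principle (Section \ref{sec:max}), the Eisenstein series and their zeta integrals (Section \ref{sec:eis}), and the congruences (Section \ref{sec:cong}). Part 3 deduces the main theorem.

\subsubsection*{Main result.}
Let $G$ have rank $n$ and signature $(a_\tau)$, where $\tau$ runs over the embeddings of the CM field. Let $m_\tau$ be the least $a_{\tau'}$ among the $\tau'$ inducing the same $p$-adic place as $\tau$. The ordinary locus is non-empty exactly when $m_\tau=a_\tau$ for all $\tau$. A weight $\kappa=(\kappa_{\tau,j})_{j\le a_\tau}$ and a Hecke character $\chi$ of infinity type $(k_\tau)$ form a critical pair if $k=k_\tau+k_{\bar\tau}\ge n$ and $\kappa_{\tau,j}\ge k_\tau$. Inside the space of $p$-adic weights of $P$ and $p$-adic Hecke characters, let $\YY$ be the subvariety through a given critical pair on which
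\[
 \kappa_{\tau,j}-k_\tau\ \text{ is constant for all } j>m_\tau .
\]
The following summarizes Theorem \ref{thm:main} and Corollary \ref{cor:hecke}.

\begin{theorem*}
Let $p$ be an odd prime at which $G$ is unramified, and let $P\subset G_{\QQ_p}$ be a parabolic subgroup adapted to the signature, for instance a Borel subgroup. Fix an auxiliary split prime $\q$. There is a unique analytic function $\LL$ on $\YY$, with values in $p$-adic modular forms on $G\times G$, whose value at every classical point is
\[
 \Omega(\kappa,\chi)\,\frac{\Gamma(\kappa,\chi)}{\dim\kappa}\sum_\pi
 \bigl(E_\q\,E_p\,L^{S,p}\bigr)\Bigl(\frac{k-n+1}{2},\pi,\chi\Bigr)\,\mathbf K_\pi .
\]
Here $\pi$ runs over the $P$-ordinary holomorphic cuspidal representations of the given weight and level, $\Omega$ is a period, $\Gamma$ is a product of gamma values, $E_\q$ and $E_p$ are explicit Euler factors, and $\mathbf K_\pi\ne0$ is the inverse of the Petersson pairing on the ordinary forms of $\pi$.

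The function $\LL$ has finite order of growth, and it gives scalar $p$-adic $L$-functions over the $P$-ordinary Hecke algebra. If the ordinary locus is non-empty, these are bounded measures and $E_\q$ can be removed.
\end{theorem*}

None of the conjectures of \cite{Mar24} is used, and neither are its hypotheses on $\pi$ and on the Hecke algebra. For signature $(2,1)$ over an imaginary quadratic field and $p$ inert, $\YY$ has dimension four and maps onto the whole three-dimensional weight space.

\subsubsection*{Additional comments.}
We do not treat $p=2$ or the finitely many ramified primes. When the ordinary locus is empty, every critical pair lies on some $\YY$, but we prove no congruence between different varieties $\YY$. In that case we also keep the factor $E_\q$ and do not determine the exact order of growth. Coefficients are taken in $\CC_p$. We use unitary groups in place of similitude groups, which does not change the standard $L$-functions.

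The sections at $p$ extend those of \cite{EHLS,Mar24}. The use of nearly holomorphic forms, and the statement as a family of forms on $G\times G$, follow Z.~Liu \cite{LiuZ}. Proving growth conditions through binomial sums of Fourier coefficients follows \cite{CP}. Hodge--Tate coordinates at infinite level are due to Scholze \cite{Sch}, although we only need them modulo $p^r$.

\part{$P$-ordinary theory on the $\mu$-ordinary locus.}

\section{Notation and conventions.}

Let $\KK$ be a CM field with maximal real subfield $F$. Let $V$ be a non-degenerate skew-hermitian $\KK$-space of dimension $n$, and view $G=U(V)$ as a group over $\QQ$. The prime $p$ is odd and unramified in $\KK$, and $V_p=V\otimes\QQ_p$ contains a self-dual lattice $\mathbb V$. Up to scaling the form, this says that $G$ is unramified at $p$.

We identify $\CC$ with $\CC_p$. The symbol $|\cdot|$ is the $p$-adic absolute value, while $\|\cdot\|_\KK$ and $\|\cdot\|_F$ are the idelic norms. We write $\tau\mid w$ if $\tau:\KK\to\CC$ induces the place $w\mid p$, and $V_\CC=\bigoplus_\tau V_\tau$.

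A point of the Shimura variety of $G$ is a pair $(A,\eta)$. Here $A$ is a polarized abelian variety with $\KK$-action up to isogeny, and $\eta:V\otimes\Ad_f\to H_1(A,\Ad_f)$ is an isometry. Put $a_\tau=\dim(\Lie A)_\tau$. Integral structures at $p$ always refer to the member of the isogeny class with Tate module $\eta(\mathbb V)$. At neat level, hyperspecial at $p$, each connected component is a component of a PEL moduli space. It therefore has a smooth model over $\OO_{\CC_p}$ with a smooth compactification \cite{Lan}.

\subsection{Parabolic subgroups.}
Let $P=LN\subset G_{\ZZ_p}$ be the stabilizer of a self-dual flag of $\KK_p$-submodules of $V_p$. We assume that $P$ is \emph{adapted}: for every $\tau$, some member of the flag has $\tau$-part of dimension $a_\tau$. Borel subgroups are adapted, and so are the parabolic subgroups of \cite{Mar24}. Fix a Borel subgroup $B\subset P$ and a maximal torus of $B\cap L$.

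Call these $\tau$-parts $V_\tau^+$. Their sum $V^+$ is a Lagrangian of $V_\CC$, and the opposite flag gives a complement $V^-$. The common stabilizer of $V^+$ and $V^-$ is $M=\prod_\tau\GL(V_\tau^+)$. Let $\p^\pm$ be the nilradical of the stabilizer of $V^\pm$, so that $\p^+\subset\Lie N_\CC$. Let $\kappa_\can$ be the determinant of $M$ on $\p^+$.

Let $X$ be the largest $\KK_p$-submodule of $V_p$ with $X_\CC\subset V^+$. Then $\dim X_w=\min_{\tau\mid w}a_\tau$, and there is an $L$-stable decomposition
\[
 V_p=X\oplus V_0\oplus X^* .
\]
The ordinary locus is non-empty exactly when $V_0=0$. The stabilizer $R\supset P$ of $X$ has unipotent radical $N_R$ and Levi factor $\GL(X)\times G_0$, where $G_0=U(V_0)$.

Put $N_0=N(\ZZ_p)$ and $N_0^-=N^-(\ZZ_p)$. Fix $r_0\ge1$. Let $J=J_X\times J_0$ be the principal congruence subgroup of level $p^{r_0}$ of $L(\ZZ_p)$, and let $Z=Z_X\times Z_0$ be its image in $L/L^{\mathrm{der}}$. Fix a central cocharacter of $L$ whose value $t$ at $p$ strictly contracts $N$.

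Finally, fix a neat level $K^p=\prod K_v$ and a finite set $S$ of finite places of $F$ prime to $p$. Outside $S$, we assume that $\KK/F$ is unramified and that $K_v$ is the stabilizer of a self-dual lattice.

\subsection{Modular forms.}
A \emph{frame} of $A$ is a $\KK\otimes\CC$-linear isometry $\varepsilon:V_\CC\to H_1^{\dR}(A)$ that carries $V^-$ to the Hodge filtration. It identifies $V^+$ with $\Lie A$. A \emph{form} is an algebraic function $f(A,\eta,\varepsilon)$ of finite level, with moderate growth at the cusps. The Gauss--Manin connection lets $\Lie G_\CC$ act on forms, and $f$ is holomorphic if $\p^-f=0$. A base point with a frame compatible with its Hodge decomposition identifies forms with nearly holomorphic automorphic forms on $G(\Ad)$.

A weight is a dominant character $\kappa=(\kappa_{\tau,1}\ge\dots\ge\kappa_{\tau,a_\tau})_\tau$ of $B\cap M$. We write $\dim\kappa$ for the dimension of the corresponding representation of $M$. A form has weight $\kappa$ if $f(A,\eta,\varepsilon b)=\kappa(b)f(A,\eta,\varepsilon)$ for $b\in B\cap M$. If $\kappa/\kappa_\can$ is dominant for $G$, holomorphic cusp forms of weight $\kappa$ generate the holomorphic discrete series.

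\subsection{Classical points and the variety $\YY$.}\label{ss:Y}
Let $\Cl$ be the ray class group of $\KK$ of conductor $\mathfrak np^\infty$, with $\mathfrak n$ supported above $S$. Let $\chi$ be a Hecke character of conductor dividing $\mathfrak np^\infty$ with $\chi_\infty(x)=\prod\tau(x)^{k_\tau}$. Put
\[
 k=k_\tau+k_{\bar\tau},\qquad \chi=\chi_u\|\cdot\|_\KK^{k/2},\qquad s_\chi=\frac{k-n+1}2,\qquad
 \hat\chi(x)=\chi_f(x)\prod_\tau\tau(x_p)^{k_\tau}.
\]
Then $\hat\chi$ is a character of $\Cl$. The pair $(\kappa,\chi)$ is \emph{critical} if $k\ge n$ and all $\rho_{\tau,j}=\kappa_{\tau,j}-k_\tau$ are non-negative. In that case $\kappa/\kappa_\can$ is dominant. An \emph{exponential factor} is a function $c_0\prod c_\tau^{k_\tau}\prod c_{\tau,j}^{\kappa_{\tau,j}}$ with non-zero constants.

Fix a critical pair $(\kappa^\circ,\chi^\circ)$ and put $\mathcal G=Z\times\Cl$.

\begin{definition}
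A \emph{classical point} is a triple $(\kappa,\psi,\chi)$ such that $(\kappa,\chi)$ is critical, $\kappa/\kappa^\circ$ is a character of $L$, $\psi$ is a character of $Z$ of finite order, and
\[
 \rho_{\tau,j}=\rho^\circ_{\tau,j}\qquad\text{for all } j>\dim X_\tau .
\]
We identify it with the character $\lambda=(\psi\kappa/\kappa^\circ,\hat\chi)$ of $\mathcal G$.
\end{definition}

We use characters $u_1,\dots,u_e$ of $\mathcal G$ of two kinds.
\begin{itemize}
\item Let $\Sigma$ run over one CM type and the $[F:\QQ]$ types that differ from it at one place. These form a basis of the lattice of infinity types. Choose $\chi_\Sigma$ of type $\Sigma$ and $p$-power conductor, and put $u_\Sigma=(\prod_{\tau\in\Sigma}\det V_\tau^+,\hat\chi_\Sigma)$.
\item For each $\tau$ and each non-zero member $V'\subset X_\tau$ of the flag of $V_\tau$, take $(\det V',1)$.
\end{itemize}
Their differentials are linearly independent. The differentials of two classical points differ by an integral combination of the $du_i$.

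Let $\YY$ be the rigid variety over $\CC_p$ of characters $\lambda$ of $\mathcal G$ with $d\lambda\in d\lambda^\circ+\sum\CC_p\,du_i$, where $\lambda^\circ=(1,\hat\chi^\circ)$. Let $\mathcal G_r\subset\mathcal G$ be the image of the congruence subgroup of level $p^r$ of $L(\ZZ_p)\times\OO_{\KK,p}^\times$. The affinoids $\YY_r$, defined by $|\lambda-1|\le|p|$ on $\mathcal G_r$, exhaust $\YY$.

The \emph{cone} of a classical point $\lambda_0$ is the set of all $\lambda_0\omega u^m$, where $\omega$ has finite order and $m\in\ZZ_{\ge0}^e$.

\begin{lemma}\label{lem:dense}
Every cone consists of classical points and is Zariski dense in $\YY$. The intersection of two cones contains a cone.
\end{lemma}

\begin{proof}
Only the density needs proof. The coordinates of $d\lambda-d\lambda_0$ map $\YY$ to affine $e$-space. This map is a base change of the logarithm, so the preimage of a closed polydisc about $0$ is a disjoint union of finite \'etale covers. Each connected component of it thus contains a point $\lambda_0\omega$. Near that point $x\mapsto\lambda_0\omega u^x$ is a chart, and the sufficiently divisible $x\in\ZZ_{\ge0}^e$ are Zariski dense in it.
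\end{proof}

\section{$P$-ordinary $p$-adic modular forms.}

\subsection{Igusa frames.}
We use the following facts from \cite{Wed} and \cite[\S\S1.2, 1.3, 2.1]{Moo}. The $\mu$-ordinary locus is dense in the special fibre. At one of its points, $A[w^\infty]$ has a slope filtration whose graded pieces are powers of $p$-divisible groups of $\OO_w$-height one, depending only on the signature. The filtration lifts uniquely to the universal deformation, and its graded pieces are rigid. The $\OO_w$-heights of its steps are $0$, $n$ and the $a_\tau$ with $\tau\mid w$. If $H_\tau$ is the $\tau$-part of $H_1^\dR$ of the step of height $a_\tau$, then $H_\tau$ maps isomorphically to $(\Lie A)_\tau$.

Let $P_1=L_1N_1\supset P$ stabilize the members of our flag that have these dimensions. Let $\Ig$ be the set of $(A,\eta)$ with good $\mu$-ordinary reduction such that $\eta$ carries the flag of $P_1$ to the slope filtration of the rational Tate module. It is non-empty and stable under $G(\Ad_f^p)\times P_1(\QQ_p)$.

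Trivialize $\ZZ_p(1)$ by the $e^{2\pi i/p^r}$. For $A$ with good reduction, the Hodge--Tate map $\mathrm{HT}:\Lie A\to T_pA\otimes\OO_{\CC_p}$ is injective and functorial in $A[p^\infty]$. It is an isomorphism for $\mu_{p^\infty}$. Put
\[
 \htt(A,\eta,\varepsilon)=\eta^{-1}\circ\mathrm{HT}\circ\varepsilon:V^+\longrightarrow V_\CC .
\]
On the $\tau$-part of the Lie algebra of a graded piece, $\mathrm{HT}$ is an integral isomorphism times a period of a group of height one. These periods define a central element $c\in L_1(\CC_p)$, independent of the point and trivial on $X$.

An \emph{Igusa frame} at $y\in\Ig$ is a frame with $\varepsilon(V_\tau^+)=H_\tau$ for all $\tau$ and $\htt\in c\,(N_1\cap M)(\CC_p)$. The Igusa frames at $y$ form a torsor under $(N_1\cap M)(\CC_p)$, and at least one of them is integral. If $g\in P_1(\QQ_p)$ acts on $V^+$ as $\bar g\in M$, then $\varepsilon\bar g$ is an Igusa frame at $yg$.

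For a form $f$ of weight $\kappa$, put $f^\natural(y)=f(y,\varepsilon)$ with $\varepsilon$ an Igusa frame. Then
\begin{equation}\label{eq:equiv}
 f^\natural(yg)=\kappa(g)\,(gf)^\natural(y)\qquad(g\in B(\QQ_p)).
\end{equation}

\begin{lemma}\label{lem:inj}
The function $f^\natural$ is bounded, and it vanishes only if $f=0$.
\end{lemma}

\begin{proof}
The integral frames over the good reduction locus form a quasi-compact space, which gives the bound. Suppose $f^\natural=0$. Write a point of $\Ig$ as $(z,g)$ with $z$ in the symmetric domain, and let $\varepsilon$ be an Igusa frame there. For any $g'$ we have $f(\gamma z,g',\gamma\varepsilon)=0$ whenever $\gamma\in G(\QQ)$ and $\gamma^{-1}g_p'$ is close to $g_p$. By weak approximation these $\gamma$ are dense in $G(\RR)$. A holomorphic function on the frame bundle of the domain that vanishes on $G(\RR)\varepsilon$ is zero.
\end{proof}

\subsection{The $P$-ordinary projector.}
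On $N_0$-invariant forms of weight $\kappa$, put
\[
 U_P=(\kappa/\kappa_\can)(t)\sum_{x\in N_0/tN_0t^{-1}}xt .
\]
We write $\|\cdot\|$ for the supremum norm.

\begin{proposition}\label{prop:U}
For finitely many $N_0$-invariant forms $f_i$ of arbitrary weights, $\|\sum(U_Pf_i)^\natural\|\le\|\sum f_i^\natural\|$.
\end{proposition}

\begin{proof}
We first recall a property of traces. Let $\mathfrak U$ be a finite \'etale cover of the closed unit polydisc of dimension $d$. Call a $d$-form on $\mathfrak U$ integral if, on each member of a finite affinoid covering, it is a sum of forms $y_0\,dy_1\cdots dy_d$ with the $y_i$ power-bounded. The trace of such a form lies in $\OO_{\CC_p}\langle x\rangle\,dx_1\cdots dx_d$. Indeed, $\OO(\mathfrak U)^\circ$ is finite over $\OO_{\CC_p}\langle x\rangle$ and has reduced special fibre \cite[\S6.4]{BGR}. We may remove a proper closed subset of the special fibre of the polydisc without changing the Gauss norm. We then have a regular $d$-form and a finite morphism of smooth formal schemes, for which the trace of top forms is defined integrally.

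Let $\Phi=\sum f_i^\natural$, and scale so that $\|\Phi\|\le1$. By \eqref{eq:equiv} we must bound
\[
 \Phi'(y)=\kappa_\can(t)^{-1}\sum_x\Phi(yxt).
\]
Let $\mathbb D$ be a closed polydisc of radius $\varrho<1$ about $y$ in its residue disc. On the residue disc the graded pieces of the slope filtration are constant. Hence an integral Igusa frame at $y$ extends to an analytic one $\varepsilon$, and $\eta$ extends up to $N_1(\ZZ_p)\subset N_0$. The cosets $\eta x\,tN_0t^{-1}$ form a finite \'etale cover $\mathfrak U\to\mathbb D$, on which $\Phi(A,\eta xt)$ is an analytic function bounded by one.

The Kodaira--Spencer isomorphism attaches to each frame a top form $\omega_\varepsilon$. This is compatible with isogenies, and $\omega_{\varepsilon m}=\kappa_\can(m)^{-1}\omega_\varepsilon$ for $m\in M$. When $\varepsilon$ is integral, $\omega_\varepsilon$ generates the top forms of the smooth model. It follows that $\kappa_\can(t)^{-1}\omega_\varepsilon$ is locally a unit times the pullback of such a generator by $(A,\eta x)\mapsto(A,\eta xt)$. It is therefore integral on $\mathfrak U$. So $\Phi'\omega_\varepsilon$ is the trace of an integral form, and $|\Phi'(y)|\le\varrho^{-\dim\mathbb D}$. Let $\varrho\to1$.
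\end{proof}

\begin{corollary}\label{cor:e}
The limit $e_P=\lim U_P^{m!}$ exists on $N_0$-invariant forms of weight $\kappa$ and satisfies the inequality of Proposition \ref{prop:U}. Its image consists of holomorphic forms.
\end{corollary}

\begin{proof}
The operator $U_P$ is locally finite, and its eigenvalues are integral by Lemma \ref{lem:inj} and Proposition \ref{prop:U}. This gives the first assertion.

Suppose $e_Pf=f$ and $\p^-f\ne0$. Some highest weight vector in the tensor product of $\p^-$ with the $M$-module generated by $f$ then maps to a non-zero form. That form has weight $\kappa/\alpha$ for a root $\alpha$ of $\p^+$. The eigenvalues of $U_P$ on it are units times $\alpha(t)^{-1}$. They are not integral, a contradiction.
\end{proof}

\subsection{Structure at $p$.}
Assume that $\kappa/\kappa_\can$ is dominant. Let $S_\kappa(\psi)$ be the space of holomorphic cusp forms of weight $\kappa$ that are fixed by $K^pN_0$ and by $e_P$, and on which $J$ acts by $\psi$. Let $\Pi(\kappa,\psi)$ be the finite set of isomorphism classes of cuspidal representations contributing to it. Every $P$-ordinary holomorphic cuspidal representation of weight $\kappa$ occurs once $K^p$ and $J$ are small enough. In particular, a type as in \cite{Mar24} and all its twists are covered by taking $J$ in the kernel of the type.

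Let $r_Q$ be the normalized Jacquet functor. For $s$ in the maximal split torus, put
\[
 \vartheta(s)=|(\kappa/\kappa_\can)(s)|\,|\det(s\mid\Lie B)|^{1/2}.
\]
Choose $t_R$ for $R$ in the same way as $t$ for $P$. The next lemma should be compared with \cite[Theorem A]{Mar26b}, which concerns split primes.

\begin{lemma}\label{lem:jacquet}
Let $\pi\in\Pi(\kappa,\psi)$. The summand of $r_R(\pi_p)$ on which the eigenvalues of $t_R$ have absolute value $\vartheta(t_R)^{-1}$ is an irreducible representation $\sigma\otimes\sigma_0$ of $\GL(X)\times G_0$. For $\varphi\in\pi_p^{N_0}$, the vector $e_P\varphi$ depends only on the image of $\varphi$ in this summand.
\end{lemma}

\begin{proof}
Let $s$ be the value at $p$ of a dominant cocharacter, with associated parabolic subgroup $Q$. The representation $\pi$ occurs in Betti cohomology with coefficients in the dual of the algebraic representation of highest weight $\kappa/\kappa_\can$. The element $(\kappa/\kappa_\can)(s)\,s$ preserves a lattice in these coefficients. Hence, as in \cite{Hid98},
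\begin{equation}\label{eq:exp}
 |a|\,\vartheta(s)\le1\quad\text{for each eigenvalue $a$ of $s$ on } r_Q(\pi_p).
\end{equation}
The image of $e_P$ injects into $r_P(\pi_p)$ \cite[\S4.1]{Cas}, as the part where equality holds for $s=t$. A power of $t$ is the product of $t_R$ and a dominant element, so equality holds there for $t_R$ too. This proves the last assertion and shows that the summand is non-zero.

Let $\sigma'$ be an irreducible quotient of the summand, so that $\pi_p\subset\mathrm{Ind}_R^G\sigma'$. By the geometric lemma, $r_R\mathrm{Ind}_R^G\sigma'$ has one graded piece for each minimal double coset representative $w$, and the piece for $w=1$ is $\sigma'$. On the piece for $w\ne1$, the eigenvalues of $t_R$ are eigenvalues $a$ of $s=w^{-1}t_Rw\neq t_R$ on the Jacquet module of $\sigma'$ attached to $s$. For large $m$ the element $st_R^m$ is dominant, and \eqref{eq:exp} for it gives $|a|\vartheta(s)\le1$. Since $\vartheta$ comes from a strictly dominant weight, $\vartheta(s)>\vartheta(t_R)$. So $|a|\vartheta(t_R)<1$, and the summand is $\sigma'$.
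\end{proof}

\subsection{Petersson tensors.}\label{ss:K}
Let $\varphi_1,\varphi_2,\dots$ be a basis of the $\pi$-part of $S_\kappa(\psi)$. Write $\av$ for averaging operators. Write $\mathrm{pr}_\infty$ for the projection of $\pi_\infty$ to the highest weight line of its lowest $K$-type. Define cusp forms $\varphi_i^\vee$ of type $\pi^\vee$ by
\begin{equation}\label{eq:dual}
 e_P\,\av(N_0)\,\av(J,\psi)\,\av(N_0^-)\,\av(K^p)\,\mathrm{pr}_\infty\,\varphi=\sum_i\langle\varphi,\varphi_i^\vee\rangle\,\varphi_i
\end{equation}
for cusp forms $\varphi$ of type $\pi$. The bracket is the bilinear Petersson integral.

Put $T=\av(N_0)\,t$. For large $m$ the form $t^mT^{-m}\varphi_j$ is $N_0^-$-invariant, so the left side of \eqref{eq:dual} sends it to $\varphi_j$. Thus the $\varphi_i^\vee$ are dual to the $\varphi_i$ for the modified Petersson pairing $\langle t^mT^{-m}\varphi,\varphi'\rangle$ of Hida theory. In particular
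\[
 \mathbf K_{\pi,\psi,\chi}=\sum_i\varphi_i\otimes\bigl(\varphi_i^\vee\cdot\chi\circ\det\bigr)
\]
is non-zero. Its second factor is a holomorphic form for the space $-V$.

\subsection{The Hecke algebra.}
Let $\OO$ be the ring of integers of a large finite extension of $\QQ_p$, and put $\Lambda=\OO[[Z]]$. Let $\mathcal H$ be the spherical Hecke algebra outside $S$ and $p$. If $\kappa/\kappa^\circ$ is a character of $L$, each $\pi\in\Pi(\kappa,\psi)$ gives a character $x_\pi$ of $\Lambda\otimes\mathcal H$, equal to $\psi\kappa/\kappa^\circ$ on $Z$. Let $\TT$ be the quotient of $\Lambda\otimes\mathcal H$ by the intersection of the kernels of all these characters.

\begin{proposition}\label{prop:finite}
The algebra $\TT$ is finite over $\Lambda$.
\end{proposition}

\begin{proof}
We use the method of \cite{Hid95}. Put $I_r=N^-(p^r)JN_0$, where $N^-(p^r)$ is the congruence subgroup, and $I=I_{r_0}$. Let $\Xi$ be a stable lattice in the dual of the representation of $L$ of highest weight $\kappa^\circ/\kappa_\can$. Let $\mathcal A$ consist of the continuous $f:I\to\Xi\otimes\Lambda$ with $f(xjx')=[j]j^{-1}f(x)$ for $j\in J$ and $x'\in N_0$. Such an $f$ is determined by its restriction to $N^-(p^{r_0})$, where $t$ acts through $x\mapsto t^{-1}xt$.

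The cohomology of level $K^pI$ with coefficients in $\mathcal A$ is computed by a finite complex of finite powers of $\mathcal A$. On this complex $U_P$ lifts to a matrix over $\ZZ[ItI]$. Modulo any open ideal of $\Lambda$, high powers of the matrix send each element into a fixed finite submodule, because $t$ lowers the level of a locally constant function. So the ordinary projector exists and cuts out a perfect complex of $\Lambda$-modules.

Now specialize at $\psi\kappa/\kappa^\circ$ and take $r$ large. Consider the saturated submodule of functions that come, on each coset of $N^-(p^r)$, from the dual of the algebraic representation of $G$ of highest weight $\kappa/\kappa_\can$. It contains the functions that are constant on $N^-(p^{r_0})$. Hence $t$ is locally nilpotent modulo $p$ on the quotient, and the submodule has the same ordinary cohomology. By Shapiro's lemma this is classical cohomology of level $K^pI_r$ and nebentypus $\psi$, in which $x_\pi$ occurs. So every $x_\pi$ lies in the support of the cohomology of the perfect complex, which is a finite $\Lambda$-module.
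\end{proof}

\part{A family of Siegel Eisenstein series.}

\section{A maximum principle.}\label{sec:max}

Put $W=V\oplus(-V)$, $\mathbb W=\mathbb V\oplus\mathbb V$ and $H=U(W)$. For $-V$ we use the opposite flag, and we write $\Ig'$ for its Igusa set. Frames and forms for $H$ are defined by $W^+=V^+\oplus V^-$ and $W^-=V^-\oplus V^+$. Put
\[
 Y=X\oplus X^*\subset W_p ,
\]
with $X$ in the first summand and $X^*$ in the second. Then $Y_\CC\subset W^+$.

\subsection{$Y$-points and $Y$-cusps.}
Over a $p$-adic base, an embedding $j:(Y\cap\mathbb W)\otimes\mu_{p^r}\to A$ lifts uniquely to the universal vector extension of $A$. It therefore induces a map $j_*$ from $Y\cap\mathbb W$ to $H_1^\dR(A)/p^r$.

\begin{definition}
A \emph{$Y$-point} is a triple $(A,\eta,\varepsilon)$ for $H$ such that $A$ has good reduction, $\eta|_Y$ comes from a closed embedding $j$ of $(Y\cap\mathbb W)\otimes\mu_{p^\infty}$, and $\varepsilon$ is integral with $\varepsilon|_Y=j_*$.
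\end{definition}

A point of $\Ig\times\Ig'$ with integral Igusa frames is a $Y$-point.

Fix integral generators $\mathbf e_\tau$ of $\bigwedge^nW_\tau^+$. For $\bv\in\bigwedge^n_{\KK_p}W_p$ define the \emph{Hodge--Tate coordinate}
\[
 \ell_\tau(\bv)=\langle\htt(\mathbf e_\tau),\bv\rangle ,
\]
where the pairing is conjugate-linear in $\bv$. It is a function of $(A,\eta,\varepsilon)$. Since $\htt$ is integral, $|\ell_\tau(\bv)|\le\|\bv\|$ at every $Y$-point, for the norm defined by $\bigwedge^n\mathbb W$.

Fix rational Lagrangians $D,D'\subset W$ with dual bases that together form a basis of $\mathbb W$. Let $\mathbf n(b)$, $b\in\Her_n$, be the unipotent radical of the stabilizer of $D$. The symmetric domain is a tube, and $A_z$ has Hodge filtration $\mathbf n(z)D'_\CC$. Let $\varepsilon_z:W_\CC\to H_1^\dR(A_z)$ be $\mathbf n(z)$ preceded by multiplication by $(2\pi i)^{-1}$ on $D$.

\begin{definition}
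A \emph{$Y$-cusp} is a pair $(h,\phi)\in H(\Ad_f)\times H(\OO_{\CC_p})$ with
\[
 h_p\in H(\ZZ_p),\qquad h_pY\subset D_p,\qquad \phi W^-=D'_\CC,\qquad \phi|_Y=h_p|_Y .
\]
\end{definition}

The expansion of a form at $(h,\phi)$ is $f(A_z,h,\varepsilon_z\phi)=\sum_\beta a(\beta)q^\beta$. The expansion of $\ell_\tau(\bv)$ is the constant obtained from $\htt=h_p^{-1}\circ\mathrm{pr}_D\circ\phi$.

\subsection{The principle.}

\begin{proposition}\label{prop:max}
Let $\FF$ be a polynomial in forms on $H$ and Hodge--Tate coordinates. Fix a finite place $v_0\nmid p$ of $F$ and an element $h_0$ of the unitary group of $W_{v_0}$. Suppose that the expansion of $\FF$ has integral coefficients at every $Y$-cusp with $h_{v_0}=h_0$. Then $|\FF|\le1$ at every $Y$-point.
\end{proposition}

\begin{proof}
\emph{Ordinary points.} Consider the ordinary pairs $(A,\eta_1)$ for which $\eta_1(D_p)$ is the rational Tate module of the connected part. Such a pair has a canonical isometry $\varepsilon(\eta_1):W_\CC\to H_1^\dR(A)$. It is $j_*$ on $D$, which is the unit root splitting, and it sends $D'$ to the Hodge filtration. On the Mumford object at a cusp it is $\varepsilon_z$; see \cite[\S1.12]{Kat78} and \cite{Eis12}.

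Every ordinary $Y$-point has the form $(A,\eta_1h_p,\varepsilon(\eta_1)\phi)$, with $h_p$ and $\phi$ as in the definition of a $Y$-cusp. Fix $h_p$ and $\phi$. Then $\htt$ is constant, so $\FF$ is a bounded $p$-adic modular function of $(A,\eta_1)$. Translation by a central element of $\GL(D_p)$ moves it to the usual Igusa tower. Each connected component of the Shimura variety has irreducible special fibre \cite{Lan}, and has a cusp with $h_{v_0}=h_0$ by weak approximation. The $q$-expansion principle \cite[Ch.~8]{Hid04} bounds $\FF$ by its expansions at the cusps of the tower above these. Those are expansions at $Y$-cusps. Hence $|\FF|\le1$ at ordinary $Y$-points.

\emph{General points.} Take any $Y$-point and a large $r$. Let $\mathfrak S$ be the $p$-adic completion of the smooth model, at a fixed small level away from $p$. Let $\mathfrak S_r\to\mathfrak S$ classify the closed $\OO_\KK$-linear embeddings $j$ of $(Y\cap\mathbb W)\otimes\mu_{p^r}$. This map is \'etale, by the rigidity of groups of multiplicative type \cite[IX, \S3]{SGA3}. The ordinary locus is dense in the special fibre of $\mathfrak S$, since $H$ has signature $(n,n)$ \cite{Wed}. It is therefore dense in that of $\mathfrak S_r$.

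Choose an affine neighbourhood of our point in $\mathfrak S_r$. On it choose an integral frame that extends the given one and agrees with $j_*$ on $Y$ modulo $p^r$. Let $\mathfrak U$ be the finite \'etale cover of its generic fibre that classifies $\eta$ modulo $p^r$ with $\eta|_Y=j$. The reduction of $\mathrm{HT}$ modulo $p^r$ is defined by the $p^r$-torsion, so $\htt$ modulo $p^r$ is a matrix over $\OO(\mathfrak U)^\circ/p^r$. Substituting a lift of this matrix in $\FF$ gives an analytic function $\FF_r$ on $\mathfrak U$.

The supremum of $|\FF_r|$ is attained above the ordinary locus. Indeed, it is computed from the characteristic polynomial of $\FF_r$, whose coefficients attain their norms on any dense open subset of the special fibre. Moreover, an ordinary point of $\mathfrak U$, with its frame, agrees modulo $p^r$ with an ordinary $Y$-point, because $j$ then extends to $\mu_{p^\infty}$.

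Changing the frame and $\htt$ modulo $p^r$ changes $\FF$ by $O(p^{-r})$, with a constant that depends only on $\FF$. So at the given point $|\FF|\le\max(1,O(p^{-r}))$. Let $r\to\infty$.
\end{proof}

\section{Siegel Eisenstein series and zeta integrals.}\label{sec:eis}

\subsection{Results used from the doubling method.}\label{ss:facts}
Let $\mathcal C\subset\bigwedge_\KK^nW$ be the cone of generators of the top exterior powers of Lagrangians. We realize the degenerate principal series $I(\chi)$ as the functions on $\mathcal C(\Ad)$ with $f(x\bv)=\chi(x)^{-1}f(\bv)$. Put
\[
 E_f(h)=\sum_{\bv\in\mathcal C(\QQ)/\KK^\times}f(h^{-1}\bv).
\]
Series and integrals are defined by continuation along $\chi\|\cdot\|_\KK^s$.

Let $\bv_\Delta\in\mathcal C$ correspond to the diagonal, and put $\bv(g)=(g,1)\bv_\Delta$. Let $\bv_D$ and $\bv_{D'}$ come from the bases of $D$ and $D'$, with $\langle\bv_D,\bv_{D'}\rangle=1$. With $\mathrm e$ the standard additive character, put
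\[
 \pi_v(f_v)=\int f_v(\bv(g))\,\pi_v(g)\,dg,\qquad
 W_\beta(f_v,h)=\int f_v(h^{-1}\mathbf n(b)\bv_{D'})\,\mathrm e(\tr\beta b)\,db .
\]
We write $L(s,\pi,\chi)$ for the standard $L$-function of $\pi^\vee\times\chi_u$. Its factor at a split place $w$ of $\KK$ is $L(s,\pi_w^\vee\otimes\chi_{u,w})$, where $\pi_w$ is a representation of $\GL(V_w)$. Let $\gamma(s,\pi_v,\chi)$ be the corresponding doubling $\gamma$-factor.

\smallskip
(D1) \cite{GPSR,Li}. If $E_f|_{G\times G}$ is cuspidal in the first variable, then $\chi(\det g_2)^{-1}E_f(g_1,g_2)$ is the kernel of the operator that acts on cusp forms of type $\pi$ by $\bigotimes_v\pi_v(f_v)$. Put $d_v=\prod_{j=0}^{n-1}L_v(-j,\chi|_F\,\eta_{\KK/F}^j)$. For unramified data, $d_v\pi_v(f_v)$ is $L_v(s_\chi,\pi,\chi)$ times the spherical projector.

\smallskip
(D2) \cite{Kar}, \cite{Shi82}, \cite[\S\S13, 18, 19]{Shi97}. Let $\beta$ be non-degenerate. At a finite place, $W_\beta$ is entire and equals the integral over any large lattice. For the spherical section, $d_vW_\beta$ is a Laurent polynomial in values of $\chi_v$, with coefficients integral away from $v$, and it is $1$ for almost all $v$. At a real place take the holomorphic section of weight $k\ge n$. Then $W_\beta$ vanishes unless $\beta>0$, in which case it is an exponential factor times $\prod_{j=0}^{n-1}\Gamma(k-j)^{-1}\det\beta^{k-n}q^\beta$.

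\smallskip
(D3) \cite[\S3]{KuSw}, \cite{LR}; see also \cite[\S10]{GI} and \cite{Yam}. Put $\chi^\flat(x)=\chi(\bar x)^{-1}\|x\|_\KK^n$. At a finite place there is a normalized intertwining operator $M^*:I_v(\chi^\flat)\to I_v(\chi)$, holomorphic for $k\ge n$, with
\begin{align*}
 W_\beta(M^*f,h)&=\pm\,\chi_v(\det\beta)\,\|\det\beta\|_F^{-n}\,W_\beta(f,h),\\
 \pi_v(M^*f)&=c_1\,\chi_v(c_2)\,\pi_v(-1)\,\gamma(s_\chi,\pi_v,\chi)^{-1}\,\pi_v(f).
\end{align*}
The sign depends only on the non-degenerate matrix $\beta$. The constants $c_1,c_2$ are independent of $\pi$ and $\chi$.

\subsection{Local sections.}
Let $\lambda=(\kappa,\psi,\chi)$ be a classical point.

\subsubsection*{At $p$.}
For $l\in\End_{\KK_p}(X)$ let $\mathbf z(l)\in H(\QQ_p)$ fix $Y$ and $V_0\oplus V_0$, and send
\[
 (0,x)\mapsto(lx,x),\qquad(x^*,0)\mapsto(x^*,l^*x^*)\qquad(x\in X,\ x^*\in X^*).
\]
It is central in the unipotent radical of the stabilizer of $Y$. That radical contains $N_R\times N_R^-$. For $g_0\in G_0$ put $\bw(g_0)=\mathbf z(-1)\bv(g_0)$. For $l\in\GL(X)$ we have
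\begin{equation}\label{eq:cell}
 \bv(lg_0)=\overline{\det l}^{\,-1}\,\mathbf z(l)\,\bw(g_0).
\end{equation}
The Lagrangians of the vectors
\begin{equation}\label{eq:param}
 (x,x')\,\mathbf z(l)\,\bw(g_0),\qquad x\in N_R,\ x'\in N_R^-,\ l\in\End(X),\ g_0\in G_0,
\end{equation}
are distinct and form an open set. They are the Lagrangians that meet $Y$ trivially and induce a graph in $Y^\perp/Y=V_0\oplus V_0$.

Let $\mathcal C_0$ be the set of vectors \eqref{eq:param} with $x,x',l$ integral and $g_0\in N_0JN_0^-$. These vectors are primitive at every $w\mid p$. For $\bv\in\mathcal C_0$ let $j(\bv)\in J_0$ be the middle factor of $g_0$. Given a compact open subset $\cc\subset\mathcal C_0$, let $f_\cc^0\in I_p(\chi^\flat)$ be supported on $\KK_p^\times\cc$, with value $\psi(j(\bv))^{-1}$ at $\bv\in\cc$.

Let $\Phi$ be the Schwartz function on $\End(X)$ whose Fourier transform is supported on $\GL(X)\cap N_0^-JN_0$ and satisfies
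\[
 \widehat\Phi(x'jx)=\psi(j)\,\chi_p(\det j)^{-1}.
\]
Our section at $p$ is $M^*f_\cc^\flat$, where
\[
 f_\cc^\flat=\int\Phi(l)\,\mathbf z(l)f^0_\cc\,dl .
\]

\subsubsection*{At an auxiliary place.}
Fix a place $v_0=\q\bar\q$ of $F$ outside $S$ and $p$, split in $\KK$ and unramified over $\QQ$. Define $\mathbf z(l)$, $\bw$ and $Y_\q$ as above, with $X$ replaced by $V_\q$. Let $\widehat\Phi_\q$ be the characteristic function of $\GL_n(\OO_\q)$. Let $f_{v_0}\in I_{v_0}(\chi)$ be supported on the Lagrangians transversal to $Y_\q$, with $f_{v_0}(\mathbf z(l)\bw)=\Phi_\q(l)$. Fix $h_0$ with $h_0Y_\q=D_{v_0}$.

\subsubsection*{At the other finite places.}
For $v\in S$, the section is supported on $\KK_v^\times\bv(K_v)$ and equals $1$ on $\bv(K_v)$. Elsewhere it is $d_v$ times the spherical section.

\subsubsection*{At infinity.}
We take the holomorphic section of scalar weight $\prod_\tau(\det W_\tau^+)^{k_\tau}$. The formula for $\mathbf z(l)$, with $V^+$ in place of $X$, embeds $\bigoplus\End(V_\tau^+)$ in the raising operators of $H$. Let $\Delta_{\tau,j}$ be the $j$-th leading principal minor of the matrix of these operators. With $\rho_{\tau,a_\tau+1}=0$, put
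\[
 Q_\rho=\prod_{\tau,j}\Delta_{\tau,j}^{\rho_{\tau,j}-\rho_{\tau,j+1}},\qquad
 \Gamma(\kappa,\chi)=\prod_\tau\prod_{j=1}^{a_\tau}\Gamma(\kappa_{\tau,j}+k_{\bar\tau}-a_{\bar\tau}-j+1).
\]
The section $Q_\rho f_\infty$ has weight $\kappa$ for the first copy of $G$. For the holomorphic discrete series of weight $\kappa$, the operator $\pi_\infty(Q_\rho f_\infty)$ is thus a multiple of $\mathrm{pr}_\infty$. By \cite[Theorem 1.3.1]{EL}, the multiple is an exponential factor times
\begin{equation}\label{eq:arch}
 \frac{\Gamma(\kappa,\chi)}{\dim\kappa}\prod_{j=0}^{n-1}\Gamma(k-j)^{-[F:\QQ]} .
\end{equation}

\subsection{The Eisenstein series.}
Let $f$ be the product of these sections, before applying $Q_\rho$. Suppose that $h_{v_0}=h_0$. By the choice of $f_{v_0}$, only the Lagrangians transversal to $D$ contribute to $E_f(h)$. Each Fourier coefficient is then a product of local integrals $W_\beta$, and the integral at $v_0$ vanishes for degenerate $\beta$. Such $h$ are dense modulo $H(\QQ)$. By (D2) and (D3), $E_f$ has no pole at $\chi$ and is a holomorphic form.

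Multiply $E_f$ by $\prod_j\Gamma(k-j)^{[F:\QQ]}$ and a suitable exponential factor. We obtain a form $E_\cc(\lambda)$ whose expansion at a $Y$-cusp with $h_{v_0}=h_0$ is
\begin{equation}\label{eq:qexp}
 \prod_\tau{\det}_\tau(\phi)^{k_\tau}\sum_{\beta>0}\Nm_{F/\QQ}(\det\beta)^{k-n}\prod_{v\nmid\infty}W_\beta(f_v,h_v)\;q^\beta .
\end{equation}
Here ${\det}_\tau(\phi)$ is the determinant of $\mathrm{pr}_D\circ\phi:W_\tau^+\to D_\tau$. We write $E(\lambda)$ when $\cc=\mathcal C_0$.

\begin{lemma}\label{lem:cusp}
The restriction of $Q_\rho E(\lambda)$ to $G\times G$ is cuspidal in the first variable.
\end{lemma}

\begin{proof}
Let $x\in V$ be a non-zero isotropic vector. Let $N_x\subset H$ be the unipotent radical of the stabilizer of the line through $(x,0)$. Its centre $Z_x$ lies in $G\times1$. The unipotent radical of each maximal parabolic subgroup of $G$ contains such a $Z_x$ in its centre. It therefore suffices to show that the constant term $E_x(h)$ of $E(\lambda)$ along $Z_x$ vanishes whenever $h_{v_0}=(g,g')$ lies in $G\times G$.

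Since $E(\lambda)$ is holomorphic, its zeroth Fourier--Jacobi coefficient $E_x$ is left invariant under $N_x(\Ad)$. Hence $l\mapsto E_x(h\mathbf z(l))$ is invariant under the space of $l\in\End(V_\q)$ with image in the line through $g^{-1}x$. The annihilator of this space consists of singular matrices, on which $\widehat\Phi_\q$ vanishes. As $\Phi_\q*\Phi_\q=\Phi_\q$, we get $E_x(h)=\int\Phi_\q(l)E_x(h\mathbf z(l))\,dl=0$.
\end{proof}

\subsection{Global formula.}
With $\sigma=\bigotimes_w\sigma_w$ as in Lemma \ref{lem:jacquet}, put
\begin{align*}
 E_p(s,\pi,\chi)&=\prod_{v\mid p}\gamma(s,\pi_v,\chi)^{-1}\prod_{w\mid p}\gamma(1-s,\sigma_w\otimes\chi_{u,w}^{-1})^{-1},\\
 E_\q(s,\pi,\chi)&=L(s,\pi_\q^\vee\otimes\chi_{u,\q})^{-1}\,L(1-s,\pi_{\bar\q}\otimes\chi_{u,\bar\q}^{-1})^{-1}.
\end{align*}

\begin{remark}
By multiplicativity, $E_p^{-1}$ is, up to sign, the product of $\gamma(s,\sigma_0,\chi)$ and the Godement--Jacquet factor of $\sigma$ twisted by the conjugate of $\chi_u$. For $V_0=0$ this is the modified Euler factor of \cite{EHLS,Mar24}. The value $E_\q(s_\chi,\pi,\chi)$ is non-zero if $k>2n$, by unitarity. It is also non-zero if $\pi_\q$ is tempered and $k\ne n+1$.
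\end{remark}

\begin{proposition}\label{prop:spectral}
There is a fixed $c_2\in\KK_p^\times$ such that, up to an exponential factor independent of $\q$,
\[
 (e_P\otimes1)\,Q_\rho E(\lambda)|_{G\times G}
 =\hat\chi(c_2)\frac{\Gamma(\kappa,\chi)}{\dim\kappa}\sum_{\pi\in\Pi(\kappa,\psi)}\pi_p(-1)\,(E_\q E_pL^{S,p})(s_\chi,\pi,\chi)\,\mathbf K_{\pi,\psi,\chi}.
\]
Each product $E_\q E_pL^{S,p}$ is holomorphic at $s_\chi$.
\end{proposition}

\begin{proof}
In the first variable the restriction has weight $\kappa$, level $K^pN_0$ and nebentypus $\psi$. By Lemma \ref{lem:cusp} and Corollary \ref{cor:e}, only $\pi\in\Pi(\kappa,\psi)$ contribute after applying $e_P$. By (D1) we must compute the local operators. At infinity we use \eqref{eq:arch}. At $v\in S$ the operator is a constant times $\av(K_v)$.

At $v_0$, formula \eqref{eq:cell} gives the operator $\int\Phi_\q(l)\chi_{\bar\q}(\det l)\pi_\q(l)\,d^\times l$. By the Godement--Jacquet functional equation \cite{Jac}, it is $\gamma(s_\chi,\pi_\q\otimes\chi_{u,\bar\q})^{-1}$ times the spherical projector. This scalar is $E_\q L_{v_0}$, because $\pi_\q=\pi_{\bar\q}^\vee$.

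At $p$, write $f^\flat=f^\flat_{\mathcal C_0}$. By \eqref{eq:cell}, the function $f^\flat(\bv(g))$ is supported on the elements $g=x\,l\,g_0\,x'$ with $x\in N_R(\ZZ_p)$, $x'\in N_R^-(\ZZ_p)$ and $g_0\in N_0jN_0^-$, $j\in J_0$. Its value there is
\[
 \Phi(l)\,\chi(\det l)^{-1}\|\det l\|_\KK^n\,\psi(j)^{-1}.
\]
The Haar measure is $\delta_R^{-1}\,dx\,d^\times l\,dg_0\,dx'$, where $\delta_R(l)=\prod_w\|\det l_w\|^{n-\dim X_w}$. Compose $\pi_p(f^\flat)$ with the projection to $\sigma\otimes\sigma_0$. The integral over $\GL(X_w)$ becomes
\[
 \int\Phi_w(l)\,\chi_w(\det l)^{-1}\|\det l\|^{(n+\dim X_w)/2}\,\sigma_w(l)\,d^\times l .
\]
By the functional equation this equals
\[
 \gamma(1-s_\chi,\sigma_w\otimes\chi_{u,w}^{-1})^{-1}\int\widehat\Phi_w(l)\,\chi_w(\det l)\,\sigma_w(l^{-1})\,d^\times l .
\]
Up to a constant volume, the last integral is the $\GL(X_w)$-part of $\av(N_0)\av(J,\psi)\av(N_0^-)$. The integrals over $x$, $g_0$ and $x'$ supply the other parts. By Lemma \ref{lem:jacquet} and (D3), $e_P\pi_p(M^*f^\flat)$ is therefore a constant times
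\[
 \chi_p(c_2)\,\pi_p(-1)\,E_p(s_\chi,\pi,\chi)\;e_P\,\av(N_0)\av(J,\psi)\av(N_0^-).
\]
The ratio $\chi_p(c_2)/\hat\chi(c_2)$ is an exponential factor. The formula now follows from \eqref{eq:dual}.

These computations are identities of meromorphic functions along $\chi\|\cdot\|_\KK^s$. The Eisenstein series is regular at $s=0$, and \eqref{eq:arch} and $\mathbf K_{\pi,\psi,\chi}$ are non-zero. This gives the holomorphy.
\end{proof}

\section{Congruences on the $\mu$-ordinary locus.}\label{sec:cong}

\subsection{A partition of the hermitian matrices.}
At a general $Y$-cusp the Whittaker integral at $p$ runs over an unbounded set. The next lemma supplies the powers of $p$ that keep it bounded for all $k\ge n$.

Let $v\mid p$ have residue field of order $q_v$, and put $\mathfrak o=\OO_\KK\otimes_{\OO_F}\OO_{F_v}$. Give $\Her_n(\mathfrak o)$ volume one. For $b\in\Her_n(\KK_v)$ let $p^{e(b)}\ge1$ be the largest absolute value of a minor of $b$, the empty minor included.

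\begin{lemma}\label{lem:partition}
Let $r\ge1$. Then $\Her_n(\KK_v)$ is a disjoint union of cosets $b+\Lambda_b$ of lattices with the following properties. The volume of $\Lambda_b$ is a power of $q_v$ not less than $q_v^{\,ne(b)-n^2(r+1)}$. On $b+\Lambda_b$ each minor varies by at most $p^{e(b)-r}$. Each $p^{-m}\Her_n(\mathfrak o)$ with $m\geq0$ is a union of these cosets.
\end{lemma}

\begin{proof}
Put
\[
 \mathfrak a(b)=\sum_{j\ge0}\bigl(p^{-j}\mathfrak o^n\cap p^j(\mathfrak o^n+b\mathfrak o^n)\bigr).
\]
Write $\mathfrak a(b)=a\mathfrak o^n$ and put $\Lambda_b=p^ra\Her_n(\mathfrak o)a^*$. This construction is equivariant for $\GL_n(\mathfrak o)$. Since $\KK_v/F_v$ is unramified or split, we may assume that $b$ is diagonal, with $\max(1,|b_{ii}|)=p^{e_i}$ and $e_1\ge\dots\ge e_n$. Then $e(b)=\sum e_i$ and $a=\mathrm{diag}(p^{-\lfloor e_i/2\rfloor})$. The volume of $\Lambda_b$ is $q_v^{2n\sum\lfloor e_i/2\rfloor-n^2r}$, as required, and $\Lambda_b\subset p^{-e_1}\Her_n(\mathfrak o)$.

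Let $b'\in b+\Lambda_b$. Then $|b_{ij}|\le p^{(e_i+e_j)/2}$ and $|b'_{ij}-b_{ij}|\le p^{(e_i+e_j)/2-r}$. This gives the claim on minors.

It remains to show that $\mathfrak a(b')=\mathfrak a(b)$. Perform Gaussian elimination on the pivots with $e_i>0$. It gives $b'=xb''x^*$, where $b''$ is the sum of a diagonal block with entries of absolute values $p^{e_i}$ and an integral block. Here $x$ is lower unipotent, with $|x_{ij}|\le p^{(e_i-e_j)/2-r}$ for $i>j$. So both $x$ and $a^{-1}xa$ are integral, and $\mathfrak a(b')=x\,\mathfrak a(b'')=a\mathfrak o^n$.
\end{proof}

\subsection{Fourier coefficients.}
For $\bv\in\mathcal C_0$ put
\[
 \tilde\ell_\tau(\bv)=\det(j(\bv)\mid V_\tau^+)\,\ell_\tau(\bv),\qquad
 \tilde\ell_\Sigma=\prod_{\tau\in\Sigma}\tilde\ell_\tau .
\]

\begin{lemma}\label{lem:period}
On $\Ig\times\Ig'$ with Igusa frames, $\tilde\ell_\tau(\bv)$ is a non-zero constant $\Omega_\tau$, independent of $\bv\in\mathcal C_0$.
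\end{lemma}

\begin{proof}
There $\htt(\mathbf e_\tau)$ is $\mathbf e_\tau$ times a fixed product of Hodge--Tate periods. The vector $\mathbf e_\tau$ is fixed by $N\times N^-$ and by all $\mathbf z(l)$, and $(j,1)$ multiplies it by $\det(j\mid V_\tau^+)$. So $\langle\mathbf e_\tau,\bv\rangle=\det(j(\bv)\mid V_\tau^+)^{-1}\langle\mathbf e_\tau,\bv_\Delta\rangle$. The last pairing is non-zero because $W^+$ is transversal to the diagonal.
\end{proof}

Fix a classical point $\lambda_0$, with data $k_\tau^0$, $k^0$ and $\rho^0$, and let $\delta=\deg Q_{\rho^0}$. In the rest of this section $r$ is large, and constants $C$ may depend on $\lambda_0$ but not on $r$. Partition $\mathcal C_0$ into sets $\cc$ by fixing the parameters in \eqref{eq:param} modulo $p^r$.

\begin{proposition}\label{prop:coeff}
Fix such a set $\cc$, a $Y$-cusp with $h_{v_0}=h_0$, and a matrix $\beta$. Let $\lambda=\lambda_0\omega u^m$ run over a finite subset of the cone, with $\omega$ trivial on $\mathcal G_r\cap(Z_0\times\Cl)$. The coefficient of $q^\beta$ in $Q_\rho E_\cc(\lambda)$ is a finite sum of terms
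\begin{equation}\label{eq:term}
 A\cdot(\omega u^m)(\xi)\cdot\prod_\Sigma\binom{m_\Sigma}{i_\Sigma}\tilde\ell_\Sigma(\bv)^{m_\Sigma}.
\end{equation}
Here $A\in\CC_p$, $\xi\in\mathcal G$, $\bv\in\cc$ and the integers $i_\Sigma\geq0$ do not depend on $\lambda$. They satisfy $\sum i_\Sigma\le\delta$ and $|A|\le Cp^{r(n^2[F:\QQ]+\delta)}$.
\end{proposition}

\begin{proof}
We examine the factors of \eqref{eq:qexp}, and then the operator $Q_\rho$.

(a) \emph{Places away from $p$.} By (D2), their product is a finite combination of values $\hat\chi(x)$. The coefficients are independent of $\lambda$. They are $p$-integral up to a fixed constant, because the local volumes and character sums are.

(b) \emph{The determinant.} The factor in (D3) combines with the archimedean one:
\[
 \Nm(\det\beta)^{k-n}\,\chi_p(\det\beta)\,\|(\det\beta)_p\|_F^{-n}=\hat\chi((\det\beta)_p)\cdot(\text{a unit independent of }\lambda).
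\]

(c) \emph{The variables of $X$.} Since $h_pY\subset D_p$ and $\phi|_Y=h_p|_Y$, we have
\[
 h_p\mathbf z(l)h_p^{-1}=\phi\,\mathbf z(l)\phi^{-1}=\mathbf n(b_l)
\]
with $b_l$ linear in $l$. Define $\beta_X\in\End(X)$ by $\tr\beta b_l=\tr\beta_Xl$, with traces taken to $\QQ_p$. Then $W_\beta(f_\cc^\flat,h_p)=\widehat\Phi(\beta_X)W_\beta(f_\cc^0,h_p)$.

Write $Q_\rho=Q'Q_{\rho^0}$. The operator $Q'$ involves only minors of $\End(X_\tau)$, so it multiplies the coefficient by $Q'(\beta_X)$. If $\beta_X=x'jx$ is in the support of $\widehat\Phi$, then
\[
 \widehat\Phi(\beta_X)\,Q'(\beta_X)=\psi(j)\,\chi_p(\det j)^{-1}(\rho/\rho^0)(j).
\]
This is a fixed unit times the value of $\lambda/\lambda_0$ at $(j,\det j^{-1})\in\mathcal G$.

(d) \emph{The integral $W_\beta(f_\cc^0,h_p)$.} It is an integral over a large lattice. The coordinates of $\mathbf n(b)\bv_{D'}$ are the minors of $b$, up to sign. Apply Lemma \ref{lem:partition} at each $v\mid p$, with $r$ increased by a suitable constant. Then $f_\cc^0(h_p^{-1}\mathbf n(b)\bv_{D'})$ is constant on each coset. The integral of $\mathrm e(\tr\beta b)$ over a coset is zero or a root of unity times its volume. Its absolute value is thus at most $C\prod_vq_v^{\,n^2r-ne_v}$, where $e_v=e(b_v)$.

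On a coset in the support, write $h_p^{-1}\mathbf n(b)\bv_{D'}=x\bv$ with $x\in\KK_p^\times$ and $\bv\in\cc$. Since $\bv$ is primitive, $|\tau(x)|=p^{e_v}$ for all $\tau$ above $v$. Pairing with $h_p^{-1}\bv_D$ gives
\[
 \ell_\tau(\bv)={\det}_\tau(\phi)\,\tau(\bar x)^{-1}.
\]
Therefore
\begin{equation}\label{eq:key}
 \prod_\tau{\det}_\tau(\phi)^{k_\tau}\cdot f_\cc^0(x\bv)=\|x\|_\KK^{-n}\;\hat\chi(\bar x)\,\psi(j(\bv))^{-1}\prod_\tau\ell_\tau(\bv)^{k_\tau}.
\end{equation}
As $\rho_{\tau,j}$ is fixed for $j>\dim X_\tau$, the weight component of $u^m$ on $J_0$ is $\prod_\tau(\det V_\tau^+)^{k_\tau-k_\tau^0}$. So \eqref{eq:key} is its value at $\lambda_0$ times
\[
 (\lambda/\lambda_0)\bigl(j(\bv)^{-1},\bar x\bigr)\prod_\Sigma\tilde\ell_\Sigma(\bv)^{m_\Sigma}.
\]
The value at $\lambda_0$ has absolute value $\prod_vq_v^{(2n-k^0)e_v}$. Together with the volume this gives the bound
\[
 C\prod_vq_v^{\,n^2r+(n-k^0)e_v}\le Cp^{rn^2[F:\QQ]},
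\]
because $k^0\ge n$.

(e) \emph{The operator $Q_{\rho^0}$.} For a raising operator $T$, write $\phi\exp T=\mathbf n(b(T))\,\phi(T)$ with $\phi(T)W^-=D'_\CC$. Both $b(T)$ and $\phi(T)$ are power series with integral coefficients, and $b(0)=0$. The operator multiplies the coefficient by the value at $T=0$ of
\[
 Q_{\rho^0}(\partial_T)\Bigl[\exp(\tr\beta b(T))\prod_\tau\bigl({\det}_\tau\phi(T)/{\det}_\tau\phi\bigr)^{k_\tau}\Bigr].
\]
This is an integral combination of monomials in $\beta$ times products of binomial coefficients in the $m_\Sigma$, of total degree at most $\delta$. Since $f_\cc^0$ has level $p^{r+O(1)}$, only $\beta$ with entries of absolute value at most $Cp^r$ occur.

Multiplying (a)--(e) gives the proposition.
\end{proof}

\subsection{The growth estimate.}
Let $\VV$ be the Banach space of bounded functions on $\Ig\times\Ig'$. For a classical point $\lambda$ put
\[
 \EE(\lambda)=\prod_\tau\Omega_\tau^{-k_\tau}\cdot\bigl((e_P\otimes1)\,Q_\rho E(\lambda)|_{G\times G}\bigr)^\natural\in\VV .
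\]
Extend $\EE$ linearly to the span of the classical points among the functions on $\mathcal G$.

\begin{proposition}\label{prop:growth}
Put $d=n^2[F:\QQ]+2\delta$ if $V_0\ne0$, and $d=0$ if $V_0=0$.
\begin{enumerate}
\item For all large $r$, all $\xi_0\in\mathcal G$ and all $\nu\in\ZZ_{\ge0}^e$, with $|\nu|=\sum\nu_i$,
\[
 \Bigl\|\EE\Bigl(\lambda_0\,\mathbf 1_{\xi_0\mathcal G_r}\prod_i\bigl(u_i/u_i(\xi_0)-1\bigr)^{\nu_i}\Bigr)\Bigr\|\le C^{|\nu|+1}\,p^{r(d-|\nu|)} .
\]
\item We have $\|\EE(\lambda_0g)\|\le C\|g\|$ whenever $g$ is a linear combination of characters $\omega u^m$ that factor through $Z_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:e} we may omit $e_P$. Expand the function in (1) as $\sum c_{\omega,m}\lambda_0\omega u^m$, with $\omega$ trivial on $\mathcal G_r$ and $m\le\nu$. For each set $\cc$ of the partition choose $\bv_\cc\in\cc$, and put
\[
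 \FF_\cc=\sum_{\omega,m}c_{\omega,m}\;Q_\rho E_\cc(\lambda_0\omega u^m)\;\prod_\Sigma\tilde\ell_\Sigma(\bv_\cc)^{\nu_\Sigma-m_\Sigma}.
\]
By Lemma \ref{lem:period}, the quantity to be bounded is the restriction of $\sum_\cc\FF_\cc$ to $\Ig\times\Ig'$, divided by $\prod_\tau\Omega_\tau^{k_\tau^0}\prod_\Sigma\prod_{\tau\in\Sigma}\Omega_\tau^{\nu_\Sigma}$. This division costs at most $C^{|\nu|+1}$. By Proposition \ref{prop:max} it suffices to bound the expansions of each $\FF_\cc$ by $Cp^{r(d-|\nu|)}$.

Consider one term \eqref{eq:term}. The sum over $\omega$ kills it unless $\xi\in\xi_0\mathcal G_r$. In that case, the sum over $m_i$ for a character $u_i$ of the second kind gives $(u_i(\xi/\xi_0)-1)^{\nu_i}$. For $u_\Sigma$ it gives
\[
 \binom{\nu_\Sigma}{i_\Sigma}x^{i_\Sigma}(x-y)^{\nu_\Sigma-i_\Sigma},\qquad
 x=u_\Sigma(\xi/\xi_0)\,\tilde\ell_\Sigma(\bv),\quad y=\tilde\ell_\Sigma(\bv_\cc).
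\]
Now $|u_i(\xi/\xi_0)-1|\le p^{-r}$ for all $i$. Also $\bv\equiv\bv_\cc$ and $j(\bv)\equiv j(\bv_\cc)$ modulo $p^r$, so $|x|\le1$ and $|x-y|\le p^{-r}$. The term thus contributes at most $|A|\,p^{-r(|\nu|-\delta)}$. This proves (1) when $V_0\ne0$.

Suppose $V_0=0$. Then $h_pY=D_p$, and $\mathcal C_0$ is the orbit of one vector under $h_p^{-1}\mathbf n(\Her_n(\OO_{\KK,p}))h_p$. At a $Y$-cusp each $\ell_\tau$ is a constant unit on $\mathcal C_0$, so we do not partition $\mathcal C_0$. The integral in step (d) is over this one lattice, and $x$ is a fixed unit. The whole of $Q_\rho$ falls under step (c). Hence $|A|\le C$ and $i_\Sigma=0$ in \eqref{eq:term}, and (1) holds with $d=0$.

For (2), fix one large $r$. Proposition \ref{prop:coeff} allows any $\omega$ on $Z_X$. It shows that each Fourier coefficient is a combination of values of $g$ with bounded coefficients. Apply Proposition \ref{prop:max} again.
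\end{proof}

\part{$p$-adic $L$-functions for $P$-ordinary families.}

\section{Interpolation and main result.}

\subsection{Interpolation on $\YY$.}

\begin{proposition}\label{prop:interp}
The values $\EE(\lambda)$ at the classical points extend uniquely to an analytic function $\YY\to\VV$. Its supremum on $\YY_r$ is $O(p^{dr})$.
\end{proposition}

\begin{proof}
Fix $\lambda_0$, and take $C\ge1$ as in Proposition \ref{prop:growth}. For each coset $\xi\mathcal G_r$ take the closed polydisc of radius $Cp^{-r}$ about $(u_i(\xi))_i$. Let $\mathcal B_r$ be the ring of analytic functions on the disjoint union of these polydiscs. Its dense subring of polynomials is the span of the $\omega u^m$ with $\omega$ trivial on $\mathcal G_r$. By Proposition \ref{prop:growth}(1), $g\mapsto\EE(\lambda_0g)$ extends to a map $\mathcal B_r\to\VV$ of norm at most $Cp^{dr}$. By continuity these maps are compatible with the restrictions $\mathcal B_r\to\mathcal B_{r+1}$.

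For $\lambda\in\YY$ write $d\lambda=d\lambda_0+\sum x_i\,du_i$. On $\YY_r$ we have $|x_i|=O(p^r)$. Hence, for a constant $r_1$, the binomial series
\[
 (\lambda/\lambda_0)(\xi)\prod_i\bigl(u_i/u_i(\xi)\bigr)^{x_i}\qquad(\xi\in\mathcal G/\mathcal G_{r+r_1})
\]
define an element of norm one in $\OO(\YY_r)\widehat\otimes\,\mathcal B_{r+r_1}$. These elements are compatible as $r$ varies. Their images form an analytic function on $\YY$ with the stated growth, equal to $\EE$ on the cone of $\lambda_0$. By Lemma \ref{lem:dense} it is unique and independent of $\lambda_0$. It therefore equals $\EE$ at every classical point.
\end{proof}

\subsection{Statement of the main theorem.}

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime at which $G$ is unramified. Let $P$ be an adapted parabolic subgroup, and let $\YY$ be the variety of Section \ref{ss:Y}. Fix an auxiliary split prime $\q$ as in Section \ref{sec:eis}. There is an exponential factor $\Omega_\infty$, independent of $\q$, and a unique analytic function $\LL_\q:\YY\to\VV$ such that
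\[
 \LL_\q(\kappa,\psi,\chi)=\Omega(\kappa,\chi)\,\frac{\Gamma(\kappa,\chi)}{\dim\kappa}\sum_{\pi\in\Pi(\kappa,\psi)}(E_\q E_pL^{S,p})(s_\chi,\pi,\chi)\;\mathbf K_{\pi,\psi,\chi}^\natural
\]
at every classical point. Here $\Omega(\kappa,\chi)=\Omega_\infty(\kappa,\chi)\prod_\tau\Omega_\tau^{-k_\tau}$, and the $\Omega_\tau$ are the Hodge--Tate periods of Lemma \ref{lem:period}. Moreover:
\begin{enumerate}
\item The supremum of $\|\LL_\q\|$ on $\YY_r$ is $O(p^{dr})$, with $d=n^2[F:\QQ]+2\sum_{\tau,j}\rho^\circ_{\tau,j}$.
\item For each classical $\lambda_0$, the function $\LL_\q$ is bounded on the set of twists of $\lambda_0$ by all continuous characters of $Z_X$.
\item If the ordinary locus is non-empty, $\LL_\q$ is given by a bounded measure on $Z\times\Cl$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the function of Proposition \ref{prop:interp}. Divide it by the invertible function $\lambda\mapsto\lambda(1,c_2)$, and translate the first variable by $-1\in G(\QQ_p)$. By \eqref{eq:equiv}, the translation multiplies the term of $\pi$ by $\kappa(-1)\pi_p(-1)$. The formula follows from Proposition \ref{prop:spectral}. Taking $\lambda_0=\lambda^\circ$ gives (1).

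By Proposition \ref{prop:growth}(2), $g\mapsto\EE(\lambda_0g)$ extends to a bounded measure on $Z_X$. Its transform agrees with our function on a set that is Zariski dense, as in Lemma \ref{lem:dense}. This proves (2).

If $V_0=0$, Proposition \ref{prop:growth}(1) with $\nu=0$ gives a bounded measure on $\mathcal G$. For fixed $\lambda$, the terms with $\nu\ne0$ in the binomial series contribute an amount that tends to zero with $p^{-r}$. So the value at $\lambda$ is the limit of the Riemann sums of $\lambda/\lambda_0$. This proves (3).
\end{proof}

\subsection{Functions on the Hecke algebra.}
Let $\mathfrak d$ be the ideal of $\TT\otimes_\Lambda\TT$ formed by the $\theta$ with $(T\otimes1)\theta=(1\otimes T)\theta$ for all $T\in\TT$. Let $c_\theta\in\TT$ be the image of $\theta$ under multiplication.

If $\TT$ is unramified over $\Lambda$ at a point $x$, then $c_\theta(x)\ne0$ for some $\theta\in\mathfrak d$. Indeed, the kernel of the multiplication map is finitely generated by Proposition \ref{prop:finite}, and it vanishes near $(x,x)$. Suppose instead, as in \cite{Mar24}, that a local factor of $\TT$ is free over $\Lambda$ and Gorenstein. Then dual bases give an element $\theta=\sum T_i\otimes T_i^*$, and $c_\theta(x)$ generates the congruence ideal of $x$.

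\begin{corollary}\label{cor:hecke}
Let $\theta\in\mathfrak d$ and $(y,y')\in\Ig\times\Ig'$. There is an element $L_\q\in\TT\otimes_\Lambda\OO(\YY)$ with the following property. If $(\kappa,\psi,\chi)$ is a classical point and $x$ is a point of $\TT$ above $\psi\kappa/\kappa^\circ$, then
\[
 L_\q(x,\chi)=c_\theta(x)\,\Omega(\kappa,\chi)\,\frac{\Gamma(\kappa,\chi)}{\dim\kappa}\sum_{\pi:\,x_\pi=x}(E_\q E_pL^{S,p})(s_\chi,\pi,\chi)\;\mathbf K_{\pi,\psi,\chi}^\natural(y,y').
\]
For any given $\pi$, one can choose $(y,y')$ with $\mathbf K_{\pi,\psi,\chi}^\natural(y,y')\ne0$ for all $\chi$. If the ordinary locus is non-empty, there is an element of $\TT\otimes_\Lambda\OO_{\CC_p}[[Z\times\Cl]][1/p]$ satisfying the same formula without $E_\q$.
\end{corollary}

Under the multiplicity one hypothesis of \cite{Mar24}, the sum has a single term.

\begin{proof}
The algebra $\Lambda\otimes\mathcal H$ acts on analytic functions $\YY\to\VV$, with $\mathcal H$ acting on the first variable. By Theorem \ref{thm:main} and Lemma \ref{lem:dense}, the kernel of $\Lambda\otimes\mathcal H\to\TT$ kills $\LL_\q$. For $\theta=\sum T_i\otimes T_i'$ put
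\[
 L_\q=\sum_iT_i\otimes(T_i'\LL_\q)(y,y').
\]
At $x$, the term of $\pi$ is multiplied by $(x\otimes x_\pi)(\theta)$. This number is $c_\theta(x)$ if $x_\pi=x$ and zero otherwise. The choice of $(y,y')$ is possible by Lemma \ref{lem:inj} and Section \ref{ss:K}, since $\chi\circ\det$ has no zero.

Suppose $V_0=0$. We remove $E_\q$ by comparing two auxiliary primes, as is done for elliptic units \cite[II.4]{dS}. The factor $E_\q$ defines an element of $\TT[[\Cl]]$. It is the product of a polynomial in $[\q]$ and a polynomial in $[\bar\q]^{-1}$, each with constant term one. The $\ZZ_p$-rank of $\Cl$ is at least two. By the Chebotarev theorem we can choose $\q$ and $\q'$ so that, in $\Cl\otimes\QQ_p$, the class of $\q$ is non-zero and the class of $\q'$ lies on neither of the lines through $\q$ and $\bar\q$.

Modulo any maximal ideal of $\TT$, the common zero locus of $E_\q$ and $E_{\q'}$ then has codimension at least two in a Cohen--Macaulay group algebra. By the local criterion of flatness, these two elements form a regular sequence in each local factor of $\TT[[\Cl]]$ in which neither is a unit. This persists after the flat base change from $\OO[[\mathcal G]]$ to $\OO_{\CC_p}[[\mathcal G]]$.

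Finally, Theorem \ref{thm:main} gives $E_{\q'}\LL_\q=E_\q\LL_{\q'}$ as measures. Since $\theta\in\mathfrak d$, it follows that $E_{\q'}L_\q=E_\q L_{\q'}$. Hence there is an $L$ with $L_\q=E_\q L$ and $L_{\q'}=E_{\q'}L$. It has the required value wherever $E_\q$ does not vanish.

It remains to treat the zeros of $E_\q$. Fix $(\kappa,\psi)$ and the infinity type of $\chi$, and repeat Sections \ref{sec:eis} and \ref{sec:cong} with two changes. At $v_0$ use $d_{v_0}$ times the spherical section. In $\mathcal C_0$ let $x'$ run over $p^{-1}N_R^-(\ZZ_p)$; this makes sense because $N_R^-$ is now a vector group. In the basis adapted to $Y$, the Whittaker function at $p$ is then supported on integral $\beta$ whose off-diagonal block $\beta_X$ is invertible and one of whose diagonal blocks vanishes modulo $p$. Such $\beta$ are non-degenerate, so $p$ replaces $v_0$ in the proof of \eqref{eq:qexp}.

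The resulting forms $(e_P\otimes1)Q_\rho E$ again satisfy the congruences of a bounded measure under finite-order twists of $\chi$. In the first variable they lie in one finite-dimensional space, that of ordinary holomorphic forms of weight $\kappa$, level $K^pN_0$ and nebentypus $\psi$. So their projections to the cusp forms with eigensystem $x$, evaluated at $(y,y')$, also form a bounded measure on $\Cl$. The basic identity of \cite{GPSR} applies to this cuspidal projection. The computation of Proposition \ref{prop:spectral} then gives its values without $E_\q$, and with $\av(N_0^-)$ in \eqref{eq:dual} replaced by the average over the larger group. This replaces each $\varphi_i^\vee$ by its average over that group. The averages are still linearly independent, by the argument of Section \ref{ss:K}. A fixed linear map on the finite-dimensional space they span, applied in the second variable before twisting by $\chi\circ\det$, restores the $\varphi_i^\vee$.

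We thus obtain a bounded measure on $\Cl$ that has the required value at every finite-order twist of $\chi$. It agrees with $L(x,\cdot)$ after multiplication by $E_\q$. Since $E_\q$ is not a zero divisor in the ring of measures on $\Cl$, the two measures are equal.
\end{proof}

\end{document}
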